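\documentclass{article}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\op}{\operatorname}
\newcommand{\CH}{\op{CH}}
\newcommand{\GL}{\textit{GL}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title{Symbol length and Brauer dimension at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime, and let $m\geq 2$. We construct a field of Brauer $p$-dimension $m$ over which some Brauer class of exponent $p$ is not a sum of $m$ symbols.
\end{abstract}

\section{Introduction}

\begin{notation}
Except in the discussion of earlier work, $p$ is an odd prime and all fields contain $\mathbb{C}$. Chow groups and Grothendieck groups are tensored with $\Zp$. We write $\Gamma_F=\op{Gal}(\overline{F}/F)$, and $\overline{Z}$ for the base change of an $F$-variety $Z$ to $\overline{F}$. For a central simple algebra $A$, the variety of right ideals of reduced dimension $r$ is denoted by $\op{SB}_r(A)$, and $\op{SB}(A)=\op{SB}_1(A)$.
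\end{notation}

By the Merkurjev--Suslin theorem, over a field containing a primitive $p$-th root of unity every Brauer class of exponent $p$ is a sum of symbol algebras of degree $p$. Its complexity can be measured by the least number of symbols in such a sum, which is called its symbol length, or by its index. This leads to two invariants of a field, compared by Kahn in \cite{Kahn}:
$$\lambda_p(F)=\sup_{\beta\in \op{Br}(F)[p]} \op{length}(\beta), \qquad \lambda'_p(F)=\sup_{\beta\in \op{Br}(F)[p]} \log_p \op{ind}(\beta).$$
The \emph{Brauer $p$-dimension} $\op{Brd}_p(F)$ is the supremum of $\lambda'_p(E)$ over the finite extensions $E/F$. It is the number that the period-index problem asks for.

Clearly $\lambda'_p(F)\leq \lambda_p(F)$, and equality holds in the standard examples. Both invariants are $1$ for non-archimedean local fields and for global fields. For function fields of $\ell$-adic curves with $\ell\neq p$, Saltman's bound $\lambda'_p\leq 2$ \cite{Saltman} was matched by Suresh's bound $\lambda_p\leq 2$ \cite{Suresh}. The analogous equality holds for the tame Brauer group of a higher local field \cite{Brussel}. For $p=2$ it holds over every field of cohomological dimension two, see \cite[3.1]{Barry}.

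For a single class the two measures can differ, since there are indecomposable division algebras of prime exponent \cite{ART, Tignol, Karpenko}. Such an example does not by itself separate $\lambda_p$ from $\lambda'_p$, because its center may carry other algebras of larger index. Whether the two field invariants can differ at an odd prime has, as far as we know, remained open. We show that they can, even when all finite extensions are taken into account.

\begin{thm}\label{main}
Let $p$ be an odd prime and $m\geq 2$. There is a field $F\supset\mathbb{C}$, whose absolute Galois group is a pro-$p$ group, with the following properties.
\begin{itemize}
\item For every finite extension $E/F$ and every $\beta\in\op{Br}(E)$, the index of $\beta$ divides $\op{exp}(\beta)^m$.
\item There is an indecomposable central division $F$-algebra of exponent $p$ and degree $p^m$.
\end{itemize}
In particular $\lambda'_p(F)=\op{Brd}_p(F)=m<\lambda_p(F)$.
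\end{thm}

Since $F$ has no proper finite extension of degree prime to $p$, the stable invariants $\tilde\lambda_p$ and $\tilde\lambda'_p$ of \cite{Kahn} differ as well. The condition $m\geq 2$ is necessary, as over such a field every algebra of degree $p$ is a symbol.

The field is built by a tower of function fields in the style of Merkurjev \cite{MerkurjevTower}, each step of which lowers the index of one algebra. Indecomposability is detected by Karpenko's criterion \cite{Karpenko}, the presence of torsion in $\CH^2$ of the Severi--Brauer variety. The closest earlier construction is Barry's \cite{Barry}. Using an appendix by Merkurjev, he carries this torsion through a tower of function fields of Pfister quadrics, in order to bound the cohomological dimension. We need to carry it through index reduction instead, and the algebras whose index we lower may be related in arbitrary ways to the one that we want to keep. This is done by the next result.

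\begin{thm}\label{reduction}
Let $r>1$ be a power of $p$. Let $A$ be a central simple $F$-algebra of exponent dividing $p$ and index dividing $r$, and put $X=\op{SB}(A)$. Let $L/F$ be a finite extension, let $B$ be a central division $L$-algebra of exponent $p$ and degree greater than $r$, and let $Y$ be the Weil restriction $R_{L/F}\op{SB}_r(B)$. Then the index of $A$ does not change over $F(Y)$, and
$$\CH^2(X)\longrightarrow \CH^2(X_{F(Y)})$$
is an isomorphism.
\end{thm}

The assertion on the index belongs to the theory of index reduction formulas \cite{Blanchet, MPW}. The new assertion is the one on Chow groups.

The group $\CH^2(X\times Y)$ is generated by Chern classes of tensor products of twisted tautological bundles. We compute these classes, torsion included, in the equivariant Chow groups \cite{Totaro, EdidinGraham} of certain disconnected groups, where it turns out that identities can be checked on a maximal torus. The use of Chern classes of representations to control torsion in $\CH^2$ of flag varieties is familiar from \cite{MNZ}.

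The argument needs $2$ to be invertible in the coefficients, so we say nothing about $p=2$. It also gives only the lower bound $\lambda_p(F)\geq m+1$, and does not determine the symbol length of the fields that we construct.

\section*{Description of content}

Section 2 collects the facts on characteristic classes that we use. Its main point is Proposition \ref{torus}, which reduces identities in codimension two to identities between quadratic polynomials.

In section 3 we introduce twisted bundles, give generators for $K_0(X\times Y)$, and show that pulling back from $X$ to $X\times Y$ is injective on $\CH^2$.

Theorem \ref{reduction} is proved in section 4. We show that the class of a bundle on $X\times Y$ in $\CH^2$ is determined by its restriction to a fiber of the projection to $Y$, up to an explicit torsion free subgroup.

In section 5 we build the tower and deduce Theorem \ref{main}.

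\section{Characteristic classes in codimension two}

\subsection{Chern classes}

Let $Z$ be a smooth variety. The classes $s_1=c_1$ and $s_2=c_1^2-2c_2$ are the first two power sums of the Chern roots. They define additive maps $s_j\colon K_0(Z)\to\CH^j(Z)$, and
\begin{equation}\label{product}
s_2(zz')=\op{rk}(z)s_2(z')+2s_1(z)s_1(z')+\op{rk}(z')s_2(z).
\end{equation}

Let $F^jK_0(Z)$ be the filtration by codimension of support. By the Riemann--Roch theorem without denominators \cite[15.3]{Fulton}, $s_2$ vanishes on $F^3K_0(Z)$, and $s_2(\mathcal{O}_V)=2[V]$ for a subvariety $V$ of codimension two. Thus $\frac12 s_2$ is inverse to the natural surjection $\CH^2(Z)\to F^2K_0(Z)/F^3K_0(Z)$. In particular $s_2\colon K_0(Z)\to\CH^2(Z)$ is surjective.

Write $t_1,\ldots,t_r$ for the standard characters of the diagonal torus of $\GL_r$, and put
$$h=t_1+\cdots+t_r,\qquad q=t_1^2+\cdots+t_r^2.$$

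\begin{lem}\label{weights}
Let $r\geq2$, and let $S$ be a representation of $\GL_r$ of dimension $\delta$ on which a scalar acts by its $k$-th power. On the diagonal torus we have $s_1(S)=ah$ and $s_2(S)=eq+fh^2$, where $a,e,f$ are integers such that
$$ra=k\delta,\qquad e=ka-rf.$$
Suppose that $r$ is a power of $p$. If $p\mid k$ then $p\mid e$, and if $p\nmid k$ then $r\mid\delta$.
\end{lem}
\begin{proof}
Let $\mu=(\mu_1,\ldots,\mu_r)$ run over the weights of $S$, with multiplicity. By symmetry
$$a=\sum\mu_1,\qquad f=\sum\mu_1\mu_2,\qquad e=\sum\mu_1^2-f.$$
Summing $\mu_1+\cdots+\mu_r=k$ over all weights gives $ra=k\delta$. Multiplying by $\mu_1$ before summing gives $(e+f)+(r-1)f=ka$. The last assertions follow.
\end{proof}

\begin{lem}\label{classu}
For every $w\geq 1$ there are classes in $\CH^{*}(B(\GL_w/\mu_p))$ which restrict to $ph$ and $p^2q$ on the diagonal torus of $\GL_w$. If $p\mid w$, there are classes which restrict to $h$ and $pq$.
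\end{lem}
\begin{proof}
Let $W$ be the standard representation. For the first assertion take $c_1(\det(W)^{\otimes p})$ and $s_2(\psi^pW)$, where $\psi^p$ is the Adams operation.

If $p\mid w$, the determinant is a character of $\GL_w/\mu_p$. By Lemma \ref{weights} we have $s_2(\Lambda^pW)=(pa-wf)q+fh^2$, where $a=\binom{w-1}{p-1}\equiv1\pmod p$. Moreover $s_2(W\otimes W^*)=2wq-2h^2$. Therefore
$$u=a^{-1}\left(s_2(\Lambda^pW)+\tfrac{f}{2}\,s_2(W\otimes W^*)\right)$$
restricts to $pq$.
\end{proof}

When $p\mid w$ we keep the names $h$ and $u$ for the last two classes.

\subsection{Equivariant identities}

Let $\tilde G=\GL_r^d\times G_1$ be a complex group, where $G_1$ is a product of general linear groups. Let $\Sigma\subset S_d$ be a Young subgroup, acting on $\tilde G$ by permuting the first $d$ factors. Let $C\subset\tilde G$ be a $\Sigma$-stable central subgroup on which the determinants of these $d$ factors are trivial. Assume that $C$ is either trivial or $\Sigma$-equivariantly isomorphic to $\mu_p^d\times\mu_p$. We call
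$$G=G^\circ\rtimes\Sigma,\qquad G^\circ=\tilde G/C$$
an \emph{admissible} group. We denote by $T$ the diagonal torus of $\tilde G$.

\begin{prop}\label{torus}
Let $G$ be admissible, and suppose that $y\in\CH^2(BG)$ restricts to zero on $T$. Consider a $G$-torsor over a smooth $F$-variety $Z$, whose induced $\Sigma$-torsor is pulled back from $\op{Spec}(F)$. Then the pullback of $y$ to $\CH^2(Z)$ is zero.
\end{prop}
\begin{proof}
The space $BG^\circ$ is simply connected, and $\pi_3(BG^\circ)=\pi_2(G^\circ)=0$. Hence $H_3(BG^\circ,\mathbb{Z})=0$ by the Hurewicz theorem. It follows that $H^4(BG^\circ,\mathbb{Z})$ is torsion free, so it injects into $H^4(BT,\mathbb{Z})$. It also follows that $H^2(BG^\circ,\mathbb{Z})=\op{Hom}(\pi_1G^\circ,\mathbb{Z})$ and $H^3(BG^\circ,\mathbb{Z})=\op{Ext}(\pi_1G^\circ,\mathbb{Z})$. These two groups are the kernel and the cokernel of the restriction of characters
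$$X^*(\tilde G)=\mathbb{Z}^d\oplus X^*(G_1)\longrightarrow X^*(C).$$
This map is zero on $\mathbb{Z}^d$. So the kernel is the direct sum of $\mathbb{Z}^d$ and a lattice with trivial $\Sigma$-action. The cokernel is either zero or the quotient of $\mathbb{F}_p^d\oplus\mathbb{F}_p$ by a submodule with trivial action.

The group $\Sigma$ and its point stabilizers are products of symmetric groups, so their first two integral homology groups are $2$-groups. By Shapiro's lemma, the groups
$$H^2(\Sigma,\Zp^d),\quad H^2(\Sigma,\Zp),\quad H^1(\Sigma,\mathbb{F}_p^d\oplus\mathbb{F}_p),\quad H^2(\Sigma,\mathbb{F}_p)$$
are all zero. Consequently
$$H^j\big(\Sigma,H^{4-j}(BG^\circ,\Zp)\big)=0\qquad\text{for } j=1,2,3.$$
The Serre spectral sequence now shows that the cohomology class of $y$ is pulled back from $B\Sigma$.

Let $y'\in\CH^2(B\Sigma)$ be the restriction of $y$ along $\Sigma\subset G$. Then $y$ and the pullback of $y'$ have the same cohomology class. For every complex linear algebraic group the cycle map $\CH^2(BG)\to H^4(BG,\Zp)$ is injective \cite[Lemma 15.1]{TotaroBook}, so $y$ is the pullback of $y'$. Its image in $\CH^2(Z)$ therefore comes from $\CH^2(\op{Spec}(F))=0$.
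\end{proof}

A first consequence is a case of the Riemann--Roch formula for coverings; compare \cite{FultonMacPherson}.

\begin{cor}\label{RR}
Let $Z$ be a smooth $F$-variety, $F'/F$ a finite extension and $\pi\colon Z_{F'}\to Z$ the projection. Then $s_2(\pi_*z)=\pi_*s_2(z)$ for all $z\in K_0(Z_{F'})$.
\end{cor}
\begin{proof}
Put $d=[F':F]$. A vector bundle of rank $r$ on $Z_{F'}$ determines a torsor on $Z$ under the admissible group $\GL_r^d\rtimes S_d$, whose $S_d$-torsor is the one defined by $F'/F$. The two sides of the formula are pullbacks of universal classes. The first is $s_2$ of the representation $(\mathbb{C}^r)^d$. The second is the transfer of $s_2$ of the first summand from its stabilizer. Both restrict on $T$ to the sum of the squares of all the coordinates, so Proposition \ref{torus} applies.
\end{proof}

\section{Preliminaries}

\begin{defin}
A \emph{twisted bundle} on an $F$-variety $Z$ is a vector bundle on $\overline Z$, together with a continuous family of semilinear automorphisms $\phi_\gamma$ covering the action of the elements $\gamma\in\Gamma_F$, such that
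$$\phi_\gamma\phi_{\gamma'}=c(\gamma,\gamma')\phi_{\gamma\gamma'}$$
for a cocycle $c\colon\Gamma_F\times\Gamma_F\to\mu_p$. For $Z=\op{Spec}(F)$ we speak of a \emph{twisted vector space}.
\end{defin}

Cocycles multiply under tensor products, and a twisted bundle with $c=1$ descends to $Z$. In general, the frames of a twisted bundle of rank $w$, taken modulo $\mu_p$, descend to a $\GL_w/\mu_p$-torsor on $Z$.

Twisted vector spaces with cocycle $c$ correspond to modules over a crossed product algebra. Their dimensions are exactly the multiples of the index of the Brauer class of $c$, and this index is a power of $p$. Every central simple algebra of exponent dividing $p$ is the descent of $\op{End}(V)$ for a twisted vector space $V$.

In this section and the next we keep the notation of Theorem \ref{reduction}. We may assume that $A$ has degree $n\geq2$. Let $N\geq pr$ be the degree of $B$, and put
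$$Y_0=\op{SB}_r(B),\qquad Z=X\times Y,\qquad\Omega=\op{Hom}_F(L,\overline F).$$
We write $\op{pr}\colon Z\to X$ for the projection.

We have $\overline X=\mathbb{P}^{n-1}$, and $\mathcal{O}(1)$ is a twisted line bundle on $X$. Let $\alpha$ be its cocycle and $x\in\CH^1(\overline X)$ its first Chern class. Likewise the tautological subbundle $\mathcal{T}$ of rank $r$ is a twisted bundle on $Y_0$.

The variety $\overline Y$ is a product of Grassmannians $\op{Gr}(r,N)$ indexed by $\Omega$, with tautological bundles $\mathcal{T}_\sigma$. Inducing the twisted structure of $\mathcal{T}$ from $\Gamma_L$ to $\Gamma_F$ gives semilinear maps $\phi_\gamma\colon\mathcal{T}_\sigma\to\mathcal{T}_{\gamma\sigma}$, such that $\phi_\gamma\phi_{\gamma'}\phi_{\gamma\gamma'}^{-1}$ acts on $\mathcal{T}_\sigma$ by a scalar $\beta_\sigma(\gamma,\gamma')\in\mu_p$. We put
$$h_\sigma=s_1(\mathcal{T}_\sigma),\qquad q_\sigma=s_2(\mathcal{T}_\sigma).$$

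Since $p\mid r$, Lemma \ref{classu} gives classes $h\in\CH^1(Y_0)$ and $u\in\CH^2(Y_0)$. We pull them back to $Y_L$ and $Z_L$ along the canonical map $Y_L\to Y_0$, keeping their names. On the component of $Z_{L\otimes\overline F}$ indexed by $\sigma$ they become $h_\sigma$ and $pq_\sigma$.

Let $0\leq i<n$, and let $\lambda=(\lambda_\sigma)_{\sigma\in\Omega}$ be a family of partitions contained in the rectangle $r\times(N-r)$. Let $F_\lambda$ be the fixed field of the stabilizer of $\lambda$ in $\Gamma_F$. Writing $S^{\lambda_\sigma}$ for the Schur functors, the bundle
$$M_{i,\lambda}=\mathcal{O}(i)\otimes\bigotimes_{\sigma\in\Omega}S^{\lambda_\sigma}\mathcal{T}_\sigma$$
is a twisted bundle on $Z_{F_\lambda}$, with cocycle $\alpha^i\prod\beta_\sigma^{|\lambda_\sigma|}$. Choose a nonzero twisted vector space $W$ over $F_\lambda$ with the inverse cocycle, of least dimension. Then $M_{i,\lambda}\otimes W$ descends to a vector bundle $E_{i,\lambda}$ on $Z_{F_\lambda}$.

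The following is a case of Panin's theorem \cite{Panin}. We recall a short argument.

\begin{prop}\label{generators}
The pushforwards to $Z$ of the bundles $E_{i,\lambda}$ generate $K_0(Z)$.
\end{prop}
\begin{proof}
The bundles $M_{i,\lambda}$ form a full strong exceptional collection on $\overline Z$, by \cite{Kapranov} and the K\"unneth formula. A nonzero map $M_{i,\lambda}\to M_{i,\lambda'}$ exists only if $\lambda'_\sigma\subset\lambda_\sigma$ for all $\sigma$. Hence there is no such map between distinct members of one Galois orbit.

It follows that the endomorphism algebra of the pushforward of $E_{i,\lambda}$ is that of the twisted vector space $W$, which is a division algebra. The sum of these pushforwards, one for each orbit, is a tilting bundle on $Z$. Its endomorphism algebra is triangular, with division algebras on the diagonal. The indecomposable projective modules over such an algebra form a basis of its Grothendieck group, and they correspond to our bundles under the tilting equivalence.
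\end{proof}

\begin{prop}\label{pullback}
The map $\op{pr}^*\colon\CH^2(X)\to\CH^2(Z)$ is injective.
\end{prop}
\begin{proof}
It is enough to prove this with integral coefficients. We use the cycle complex \cite{Rost}
$$K_2(F(Z))\xrightarrow{\partial}\bigoplus_{z\in Z^{(1)}}F(z)^*\xrightarrow{\partial}\bigoplus_{z\in Z^{(2)}}\mathbb{Z}.$$
Let $\varpi\colon Z_L\to Z$ be the projection, and choose a divisor $H$ on $Y_L$ of class $h$. A function $f\in L(X)^*$, placed on the divisor $X_L\times H$ and pushed forward by $\varpi$, gives an element $\omega_f$ of the middle term, with
$$\partial\omega_f=\varpi_*(\op{div}(f)\times H).$$

Put $K=F(X)$. The variety $Y_K$ is projective homogeneous, so by \cite{MerkurjevK2} the map
$$H^1(Y_K,\mathcal{K}_2)\longrightarrow \big(\op{Pic}(Y_{\overline K})\otimes\overline K^*\big)^{\Gamma_K}$$
is injective. The $h_\sigma$ form a basis of the Picard group, so the target is $L(X)^*$, and the class of $\omega_f$ maps to $f$. Thus every element of $H^1(Y_K,\mathcal{K}_2)$ is represented by the restriction of some $\omega_f$.

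Now let $t$ be a cycle of codimension two on $X$ such that $t\times Y=\partial\omega$. The restriction of $\omega$ to $Y_K$ is closed. After changing $\omega$ by a boundary, we may therefore write
$$\omega=\omega_f+\sum_D(D\times Y,g_D),\qquad g_D\in F(D\times Y)^*,$$
where $D$ runs over the prime divisors of $X$.

The cycle $t\times Y$ has no component over the generic point of $D$. So on $Y_{F(D)}$ the divisor of $g_D$ is the negative of the restriction of $\varpi_*(\op{div}(f)\times H)$. The geometric class of this restriction is $\sum n_\sigma h_\sigma$, where the $n_\sigma$ run through the orders of $f$ along the divisors of $X_L$ above $D$. This class vanishes, so all the $n_\sigma$ are zero.

Hence $\op{div}(f)=0$, and each $g_D$ is invertible on $Y_{F(D)}$, which means that $g_D\in F(D)^*$. We conclude that $t=\sum\op{div}(g_D)$.
\end{proof}

\section{Codimension two cycles and index reduction}

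We now prove Theorem \ref{reduction}. We first define the subgroup of $\CH^2(Z)$ that will absorb all the contributions of $Y$.

\begin{defin}
For a finite extension $F'/F$, let $\varpi\colon Z_{L\otimes F'}\to Z_{F'}$ be the projection, and put
$$\mathcal{V}(F')=\varpi_*\Big(\CH^0(Z_{L\otimes F'})\cdot u+\CH^1(Z_{L\otimes F'})\cdot h\Big)\subset\CH^2(Z_{F'}).$$
\end{defin}

By the projection formula, the pushforward along a finite extension $F''/F'$ sends $\mathcal{V}(F'')$ into $\mathcal{V}(F')$.

\begin{lem}\label{free}
The group $\mathcal{V}(F)$ injects into $\CH^2(\overline Z)$.
\end{lem}
\begin{proof}
The group $\CH^1(Z_L)$ injects into the $\Gamma_L$-invariants of $\CH^1(\overline Z)$, and the latter group has the basis $x,(h_\tau)_{\tau\in\Omega}$. The sum of the $h_\tau$ over a $\Gamma_L$-orbit is a transfer, so it is defined over $L$. Thus $\CH^1(Z_L)$ is generated by these orbit sums and by one class $y$ which becomes a nonzero multiple of $x$.

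It follows that $\mathcal{V}(F)$ is generated by $\varpi_*u$, by $\varpi_*(yh)$, and by classes $v_O$ indexed by the $\Gamma_F$-orbits $O\subset\Omega\times\Omega$. Here $v_O$ is the transfer of $h_\sigma h_\tau$ from the field $\sigma(L)\tau(L)$, for any $(\sigma,\tau)\in O$. An orbit and its transpose define the same class, so we keep only one of them. Over $\overline F$ our generators become
$$p\sum_\sigma q_\sigma,\qquad\text{a nonzero multiple of }\ x\sum_\sigma h_\sigma,\qquad\sum_{(\sigma,\tau)\in O}h_\sigma h_\tau.$$
These are linearly independent, because $n$, $r$ and $N-r$ are all at least $2$.
\end{proof}

Let $\op{res}\colon K_0(Z_{F'})\to K_0(\overline X)$ be the restriction to a geometric fiber of $Z\to Y$. It does not depend on the fiber, since on $K_0(\overline Z)=K_0(\overline X)\otimes K_0(\overline Y)$ it is $\op{id}\otimes\op{rk}$.

\begin{defin}
An element $z\in K_0(Z_{F'})$ is \emph{good} if there is $z_0\in K_0(X_{F'})$ such that
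$$\op{res}(z-\op{pr}^*z_0)=0\qquad\text{and}\qquad s_2(z-\op{pr}^*z_0)\in\mathcal{V}(F').$$
\end{defin}

The good elements form a subgroup. By Corollary \ref{RR}, the pushforward of a good element along a finite field extension is good.

\begin{prop}\label{good}
Every element of $K_0(Z)$ is good.
\end{prop}
\begin{proof}
By Proposition \ref{generators} it suffices to treat the pushforward of a bundle $E=E_{i,\lambda}$. Put $F'=F_\lambda$. Let $W$ be the twisted vector space in the definition of $E$, and let $w$ be its dimension, a power of $p$.

We also choose a twisted vector space $W'$ over $F'$ with cocycle $\alpha^{-i}$. Since the index of $A$ divides $r$, we can take its dimension to be any positive multiple of $r$. The choice matters only in step 3, where it will be specified.

\medskip
\emph{Step 1: the universal setting.} Let $\Sigma$ be the group of permutations of $\Omega$ that preserve $\lambda$, and let
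$$\tilde G=\GL_r^{\Omega}\times\mathbb{G}_m\times\GL_w\times\GL_{\dim W'}.$$
Let $C$ be the group of scalars
$$\Big((\zeta_\sigma)_\sigma,\ \zeta,\ \zeta^{-i}\prod_\sigma\zeta_\sigma^{-|\lambda_\sigma|},\ \zeta^{-i}\Big),\qquad\zeta_\sigma,\zeta\in\mu_p.$$
Then $G=(\tilde G/C)\rtimes\Sigma$ is admissible. The frames of the bundles $\mathcal{T}_\sigma$, $\mathcal{O}(1)$, $W$, $W'$, with the $\mathcal{T}_\sigma$ labelled up to $\Sigma$, form a $\tilde G\rtimes\Sigma$-torsor on $\overline Z$. The maps $\phi_\gamma$ define an action of $\Gamma_{F'}$ on its quotient by $C$. So we obtain a $G$-torsor on $Z_{F'}$, whose $\Sigma$-torsor comes from $\op{Spec}(F')$.

We give the standard representations of the factors of $\tilde G$, and their classes on $T$, the names of the corresponding bundles and classes. Each $h_\sigma$ is a character of $G^\circ$, and so is $p$ times any character of $\tilde G$.

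Consider the ideal of $\CH^*(BG)$ generated by the classes of positive degree that come from $B(\GL_w/\mu_p)$ or $B(\GL_{\dim W'}/\mu_p)$. It maps to zero in $\CH^*(Z_{F'})$, because $W$ and $W'$ come from $\op{Spec}(F')$. We call the restrictions of its elements to $T$ \emph{negligible}.

We claim that if $R$ is a virtual representation of $G$ such that
\begin{equation}\label{test}
s_2(R)|_T=\sum_{\sigma\in\Omega}(\epsilon_\sigma\cdot pq_\sigma+\chi_\sigma h_\sigma)+(\text{negligible}),
\end{equation}
for $\Sigma$-equivariant families of integers $\epsilon_\sigma$ and of characters $\chi_\sigma$ of $G^\circ$, then $s_2(R)$ pulls back to an element of $\mathcal{V}(F')$.

Indeed, the two families define classes $\epsilon\in\CH^0_G(\Omega)$ and $\chi\in\CH^1_G(\Omega)$. For the second, extend $\chi_\sigma$ trivially over the stabilizer of $\sigma$ in $\Sigma$. The classes $u$ and $h$ are also defined in $\CH^*_G(\Omega)$. The pushforward of $\epsilon u+\chi h$ to $\CH^2(BG)$ restricts on $T$ to the sum in \eqref{test}. It pulls back to an element of $\mathcal{V}(F')$, since the cover of $Z_{F'}$ associated with the $G$-set $\Omega$ is $Z_{L\otimes F'}$. The claim now follows from Proposition \ref{torus}.

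We record the classes of the representations to which we will apply this test. Let $\delta_\sigma$ be the rank of $S^{\lambda_\sigma}\mathcal{T}_\sigma$, and let $a(\lambda_\sigma)$ and $e(\lambda_\sigma)$ be the integers attached to it by Lemma \ref{weights}. For a $\Sigma$-stable subset $I\subset\Omega$, put $M_I=\bigotimes_{\sigma\in I}S^{\lambda_\sigma}\mathcal{T}_\sigma$. By \eqref{product}, on $T$ we have
\begin{equation}\label{MI}
s_1(M_I)=\sum_{\sigma\in I}a_\sigma h_\sigma,\qquad s_2(M_I)=\sum_{\sigma\in I}e_\sigma q_\sigma+\sum_{\sigma,\tau\in I}f_{\sigma\tau}h_\sigma h_\tau.
\end{equation}
The coefficients are $\Sigma$-invariant families of integers, and
$$a_\sigma=a(\lambda_\sigma)\prod_{\tau\in I\smallsetminus\{\sigma\}}\delta_\tau,\qquad e_\sigma=e(\lambda_\sigma)\prod_{\tau\in I\smallsetminus\{\sigma\}}\delta_\tau.$$

\medskip
\emph{Step 2: removing the untwisted factors.} Let $J$ be the set of $\sigma$ such that $p\nmid|\lambda_\sigma|$, and let $J^c$ be its complement. Both $M_{J^c}$ and
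$$E'=\mathcal{O}(i)\otimes M_J\otimes W$$
are representations of $G$, and $E=E'\otimes M_{J^c}$. The element $R=E-\op{rk}(M_{J^c})E'$ satisfies $\op{res}(R)=0$ and
$$s_2(R)=2s_1(E')s_1(M_{J^c})+\op{rk}(E')s_2(M_{J^c}).$$
Here $s_1(E')$ is a character of $G$. By Lemma \ref{weights}, the coefficients $e_\sigma$ in \eqref{MI} for $I=J^c$ are divisible by $p$. So $s_2(R)$ has the form \eqref{test}, and $R$ is good.

It remains to show that the pushforward of $E'$ to $Z$ is good. If $J$ is empty this is clear, as $E'$ is then pulled back from $X_{F'}$.

\medskip
\emph{Step 3: the case where $|J|\geq2$, or $|J|=1$ and $p\mid w$.} Write $M=M_J$, $\rho=\op{rk}(M)$ and $\ell=ix$. By Lemma \ref{weights} we have $r\mid\delta_\sigma$ for all $\sigma\in J$. Hence $pr\mid\rho w$, and we may choose $\dim W'=\rho w/p$. Put
$$R=E'-p\,(\mathcal{O}(i)\otimes W').$$
The second term is pulled back from $X_{F'}$, and $\op{res}(R)=0$. When we expand $s_2(R)$ on $T$ by \eqref{product}, the two terms $\rho w\ell^2$ cancel, and we find
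\begin{align*}
s_2(R)|_T={}&\big[\,w\,s_2(M)+2\,(w\ell+s_1(W))\,s_1(M)\,\big]\\
&+\big[\,\rho\,s_2(W)+2\rho\,\ell\,s_1(W)\,\big]\\
&-\big[\,p\,s_2(W')+2p\,\ell\,s_1(W')\,\big].
\end{align*}
The third bracket is negligible by Lemma \ref{classu}, since $p\mid\dim W'$ and $p\ell$ is a character of $G$.

The second bracket is negligible by the same lemma. If $|J|\geq2$ then $p^2\mid\rho$, and it is a combination of $p^2s_2(W)$ and $(p\ell)(ps_1(W))$. If $|J|=1$ then $p$ divides both $\rho$ and $w$, and it is a combination of $ps_2(W)$ and $(p\ell)s_1(W)$.

By \eqref{MI}, the first bracket equals $\sum_{\sigma\in J}(we_\sigma q_\sigma+\chi_\sigma h_\sigma)$, with
$$\chi_\sigma=2a_\sigma(w\ell+s_1(W))+w\sum_{\tau\in J}f_{\sigma\tau}h_\tau.$$
If $|J|\geq2$, then $a_\sigma$ and $e_\sigma$ are divisible by $p$. If $p\mid w$, then $w\ell$ and $s_1(W)$ are characters of $G^\circ$. In both cases $p\mid we_\sigma$ and $\chi_\sigma$ is a character of $G^\circ$. So $s_2(R)$ has the form \eqref{test}, and $E'$ is good.

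\medskip
\emph{Step 4: the case where $J=\{\sigma\}$ and $w=1$.} Suppose first that $L=F$. Then $F'=F$, and $w=1$ means that $\alpha^i\beta_\sigma^{|\lambda_\sigma|}$ has trivial Brauer class. As $p\nmid|\lambda_\sigma|$, the class of $B$ is then a multiple of the class of $A$. This contradicts $\op{ind}(B)>r\geq\op{ind}(A)$. So this case does not occur, and the proposition is proved when $L=F$.

In general, $\Gamma_{F'}$ fixes $\sigma$, so $\sigma$ makes $F'$ an extension of $L$. Let
$$\theta\colon Z_L\longrightarrow X_L\times_L Y_0$$
be the canonical map. Over $\overline F$ the bundle $E'$ is a pullback along $\theta$. The same is therefore true over $F'$, since $\theta^*\theta_*E'\to E'$ is an isomorphism. By flat base change, the pushforward of $E'$ to $Z_L$ has the form $\theta^*z$ with $z\in K_0(X_L\times_LY_0)$.

Apply the case that we have just proved to the base field $L$ and the algebras $A_L$ and $B$. We get $z_0\in K_0(X_L)$ with the same restriction to a geometric fiber as $z$, and such that
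$$s_2(z-\op{pr}^*z_0)\in\Zp\cdot u+\CH^1(X_L\times_LY_0)\cdot h.$$
The classes $\theta^*u$ and $\theta^*h$ are the restrictions of $u$ and $h$ to the diagonal component $Z_L$ of $Z_{L\otimes L}$. So $\theta^*$ sends the group on the right into $\mathcal{V}(L)$. Thus $\theta^*z$ is good, and so is its pushforward to $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
By Quillen's theorem \cite[\S 8]{Quillen}, for every extension $K/F$ the group $K_0(X_K)$ is the subgroup of $K_0(\mathbb{P}^{n-1})$ with basis
$$\op{ind}(A_K^{\otimes i})\,[\mathcal{O}(i)],\qquad0\leq i<n.$$
Under this identification $\op{res}$ is the restriction $K_0(Z)\to K_0(X_{F(Y)})$ to the generic fiber, which is surjective. By Proposition \ref{good} its image lies in $K_0(X)$. Hence $K_0(X)=K_0(X_{F(Y)})$. This shows that the index of $A$ is unchanged. Applying $s_2$, it also shows that $\CH^2(X)\to\CH^2(X_{F(Y)})$ is surjective.

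Let $t\in\CH^2(X)$ be an element of the kernel, and choose $z_0\in F^2K_0(X)$ with $s_2(z_0)=2t$. Over $F(Y)$ the element $z_0$ lies in $F^3K_0(X_{F(Y)})$. Taking closures of subvarieties, we find $z\in F^3K_0(Z)$ with $\op{res}(z)=z_0$.

We have $s_2(z)=0$. On the other hand $z$ is good, and $z_0$ is the only element of $K_0(X)$ with the same restriction to a geometric fiber. Therefore
$$\op{pr}^*(2t)=s_2(\op{pr}^*z_0-z)\in\mathcal{V}(F).$$
The class $t$ vanishes over an extension of $F$, so it vanishes in $\CH^2(\mathbb{P}^{n-1})$. By Lemma \ref{free} we get $\op{pr}^*(2t)=0$, and by Proposition \ref{pullback} we get $t=0$.
\end{proof}

\section{Fields of bounded Brauer dimension}

Fix $m\geq1$. Call an extension $K'/K$ \emph{conservative} if, for every central simple $K$-algebra $A$ of exponent dividing $p$ and index dividing $p^m$, the index of $A$ does not change over $K'$ and the map $\CH^2(\op{SB}(A))\to\CH^2(\op{SB}(A)_{K'})$ is injective.

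Conservative extensions are closed under composition. They are closed under unions of chains, since a splitting field or a rational equivalence is always defined at some stage of the chain. By transfer, finite extensions of degree prime to $p$ are conservative.

\begin{prop}\label{tower}
Every field $F_0$ has a conservative extension $F$ such that $\Gamma_F$ is a pro-$p$ group and $\op{Brd}_p(F)\leq m$.
\end{prop}
\begin{proof}
Given a field $K$, well order the set of pairs $(L,\beta)$, where $L\subset\overline K$ is a finite extension of $K$ and $\beta\in\op{Br}(L)[p]$. We build a chain of regular conservative extensions of $K$ by transfinite induction, taking unions at limit stages.

Suppose that we have reached a field $K'$ and that the next pair is $(L,\beta)$. Then $L'=L\otimes_KK'$ is a field. If the index of $\beta_{L'}$ divides $p^m$, we do nothing. Otherwise let $B$ be the division algebra in the class $\beta_{L'}$, and replace $K'$ by the function field of
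$$Y=R_{L'/K'}\op{SB}_{p^m}(B).$$
This extension is regular, and it is conservative by Theorem \ref{reduction}. The variety $\op{SB}_{p^m}(B)$ has a point over $L'\otimes_{K'}K'(Y)$, so over this field the index of $\beta$ divides $p^m$. Let $K^+$ be the union of the chain.

Put $F_{j+1}=F_j^+$ and $F_\infty=\bigcup_jF_j$. A $p$-torsion Brauer class over an algebraic extension of $F_\infty$ comes from a $p$-torsion class over a finite extension of some $F_j$. By construction its index divides $p^m$. We can therefore take for $F$ the fixed field of a Sylow $p$-subgroup of $\Gamma_{F_\infty}$.
\end{proof}

The last ingredient is Karpenko's theorem on algebras of prime exponent. All the torsion in the integral Chow groups of their Severi--Brauer varieties is $p$-primary, so nothing is lost by localizing at $p$.

\begin{thm}[{\cite[Propositions 5.1 and 5.3]{Karpenko}}]\label{Karpenko}
Let $p$ be odd and $m\geq2$.
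\begin{enumerate}
\item Let $D$ be a division algebra of index and exponent $p^m$, and let $A$ be its extension to the function field of $\op{SB}(D^{\otimes p})$. Then $A$ is a division algebra of exponent $p$, and the torsion subgroup of $\CH^2(\op{SB}(A))$ has order $p$.
\item If a central division algebra $A$ of exponent $p$ is the tensor product of two central simple algebras of degree greater than one, then $\CH^2(\op{SB}(A))$ is torsion free.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Apply the first part of Theorem \ref{Karpenko} to the symbol algebra $D=(a,b)_{p^m}$ over the rational function field $\mathbb{C}(a,b)$. We get a division algebra $A$ over a field $F_0\supset\mathbb{C}$. Let $F/F_0$ be the extension given by Proposition \ref{tower}.

The algebra $A_F$ is still a division algebra of degree $p^m$ and exponent $p$, and $\CH^2(\op{SB}(A_F))$ still has nonzero torsion. By the second part of Theorem \ref{Karpenko}, $A_F$ is indecomposable.

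If its class were a sum of at most $m$ symbols, then by comparing degrees $A_F$ would be a tensor product of $m\geq2$ algebras of degree $p$. Hence $\lambda_p(F)>m$. On the other hand,
$$m\leq\lambda'_p(F)\leq\op{Brd}_p(F)\leq m.$$

Finally, let $\beta$ be a Brauer class over a finite extension $E/F$. Its exponent is a power $p^j$, because $\Gamma_E$ is a pro-$p$ group. If $j\geq1$, the class $p^{j-1}\beta$ is split by an extension $E'/E$ of degree dividing $p^m$, and the exponent of $\beta_{E'}$ divides $p^{j-1}$. By induction on $j$, the index of $\beta$ divides $p^{jm}$.
\end{proof}

\end{document}
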